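\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\newcommand{\pf}{\medskip\noindent\textit{Proof.} }

\begin{document}

\begin{center}
{\LARGE\textbf{Direct images of $F$-isocrystals:\\[2mm] from overconvergence to arbitrary growth}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\no{Contents}
\begin{enumerate}
\item[] Introduction
\item[1.] Growth
\item[2.] Liftable case
\item[3.] Isocrystals
\item[4.] Frobenius
\item[5.] Proper and smooth case
\item[6.] Log-decay case
\end{enumerate}

\no{Abstract}

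\medskip
We prove that direct images by a proper smooth morphism preserve every growth type of isocrystals, with or without Frobenius structure. Linear growth is overconvergence, and in that case the statement is Berthelot's conjecture. Exponential growth is the logarithmic decay of Dwork--Sperber, Wan and Kramer-Miller, and we show that its rate is preserved without loss. The morphism need not be liftable or projective, and the base may be singular.

\medskip
Keywords: $F$-isocrystals, overconvergence, logarithmic decay, Monsky--Washnitzer algebras, rigid cohomology, direct images.

\section*{Introduction}

Throughout, $\V$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, residue field $k$ and fraction field $K$. We normalize the valuation by $v(\pi)=1$ and put $e=v(p)$. A variety is a separated $k$-scheme of finite type.

Berthelot conjectured that the direct images of an overconvergent $F$-isocrystal by a proper smooth morphism are overconvergent [B 1, 4.3]. For liftable morphisms this is due to Berthelot, Tsuzuki [Tsu] and \'Etesse. In [Et, (2.1)] \'Etesse constructs the Frobenius isomorphism over a smooth base and compares it with the convergent one. Shiho [Sh], Caro [Ca] and Lazda [La] proved variants of the conjecture, and Ertl and Vezzani [E-V] proved it for constant coefficients. Qin [Q] has recently proved it for all overconvergent isocrystals.

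These results do not apply to coefficients that fail to be overconvergent, such as most $p$-adic local systems or the steps of a slope filtration. One measures the failure by the degree of the defining power series modulo $\pi^n$. Overconvergence means that this degree is $O(n)$. Unit-root subcrystals typically satisfy only a bound $O(p^{rn/e})$, called $r$-log-decay [D-S], [W 1], [KM]. The exact rate matters: it governs the meromorphic continuation of $L$-functions [W 1]. General convergent isocrystals grow arbitrarily fast.

We extend the direct image theorem to this whole range. To each growth type $\G$ (1.1) we attach a category $\Isoc^\G(X/K)$. For \emph{every} $\G$ and \emph{every} proper smooth morphism of varieties $f:X\to S$, we show that the convergent direct images lift to functors
$$R^if_*:(F\text{-})\Isoc^\G(X/K)\longrightarrow (F\text{-})\Isoc^\G(S/K)$$
which commute with base change [Theorem (5.1)]. There is no hypothesis on $p$, $e$ or $k$. In particular $r$-log-decay is preserved for each $r>0$ [Corollary (6.2)]. For $r\ge1$ no better growth can be asserted [Proposition (6.3)].

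A series of superlinear growth need not converge on any strict neighbourhood, so we work with integral estimates. A perturbation divisible by $\pi$ is harmless for every growth type, provided that the homotopies used modulo $\pi$ raise degrees by an \emph{additive} constant (\S1). We obtain such homotopies from Kiehl's finiteness theorem in characteristic $p$, over an auxiliary field $k((\varpi))$ (\S2). After defining cohomology (\S3), we use Frobenius to replace $f$ by a morphism defined modulo $p$ (\S4). Its local lifts are glued by divided powers, and the main point of \S5 is that the gluing maps also raise degrees additively, for suitably chosen weights.

Several ideas are borrowed. The arguments of \S1 extend those of [M-W], [Fu] and [Me] for linear growth; noetherian rings defined by growth conditions are studied in [W 2]. Enlargements and the Frobenius reduction come from Ogus [O]. Superadditive functions are used to index cohomology theories in D'Addezio's edged crystalline cohomology [D'A]. According to [Q], D'Addezio has derived another proof of Berthelot's conjecture from that theory; we have not seen this proof.

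\section*{1. Growth}

\no{1.1.} A \emph{growth type} is a nonempty set $\G$ of functions $\tau:\mathbb N\to\mathbb R_{\ge0}$ such that:
\begin{itemize}
\item[(a)] $\tau(0)=0$, $\tau(1)>0$ and $\tau(m)+\tau(n)\le\tau(m+n)$;
\item[(b)] for $\tau,\tau'\in\G$ there is $\tau''\in\G$ with $\tau''(n)\ge\tau(n+1)+\tau'(n)$ for all $n\ge1$.
\end{itemize}
Thus $\G$ is directed. Every linear function, and every constant multiple of a member of $\G$, is dominated by a member of $\G$. ``For large $\tau$'' means for all members above a fixed one. We write $\G\le\G'$ if each member of $\G$ is dominated by a member of $\G'$. Here are examples, with $C>0$ and $c\in\mathbb N$ varying:
\begin{itemize}
\item $\G_{\rm lin}=\{Cn\}$, the smallest type;
\item $\G_r=\{C(p^{rn/e}-1)\}$, for a real number $r>0$;
\item $\{C(u(n+c)-u(c))\}$, for any strictly increasing convex function $u$;
\item $\G_{\rm all}$, the set of all functions satisfying (a).
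\end{itemize}
We fix a growth type $\G$. A bar denotes reduction modulo $\pi$, and a hat denotes $\pi$-adic completion.

\no{1.2.} Let $(\eps_i)$ be a family of symbols with degrees in $\mathbb N$, finitely many in each degree. Let $\hat V$ be the completed free $\V$-module on the $\eps_i$. For $d\ge0$ and $\tau\in\G$ consider the closed submodule
$$V(d,\tau)=\Bigl\{\sum a_i\eps_i\ :\ \deg\eps_i\le d+\tau(v(a_i))\text{ whenever }a_i\ne0\Bigr\}.$$
The union $V$ of these submodules is called a \emph{based module}. It does not change when the degrees are multiplied by a positive constant. By (b) we have $V\cap\pi\hat V=\pi V$, so the $\eps_i$ form a basis of $\bar V$. Condition (a) gives
\begin{equation}
\pi^nV(d+\tau(n),\tau)\subset V(d,\tau).\tag{1.2.1}
\end{equation}
Given $c$ and $\tau$, we also have, for large $\tau'$ and all $d$,
\begin{equation}
V(d+c,\tau)\cap\pi V\subset V(d,\tau').\tag{1.2.2}
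\end{equation}

A $\V$-linear map $T:V\to V'$ is \emph{controlled, with shift $c$}, if there is a $\tau$ such that $T\eps_i\in V'(\deg\eps_i+c,\tau)$ for all $i$. By (1.2.1), any images of the $\eps_i$ with this property define such a map, and $TV(d,\tau)\subset V'(d+c,\tau)$ for all $d$ and large $\tau$. So sums and composites of controlled maps are controlled. A $k$-linear map $\bar V\to\bar V'$ which raises degrees by a bounded amount lifts to a controlled map.

A controlled map $u$ is \emph{strict} if there is a $c$ such that each element of degree $\le d$ in the image of $\bar u$ has a preimage of degree $\le d+c$. There is then a controlled $h$ with $\bar u\bar h\bar u=\bar u$. To define $\bar h$, use a basis of the target adapted both to the degree filtration and to the image of $\bar u$.

\no{Lemma (1.3).}
\begin{itemize}
\item[(i)] \textit{If $T:V\to V$ is controlled and $\bar T=0$, then $1-T$ is bijective, and its inverse $\sum T^n$ is controlled with shift $0$.}
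\item[(ii)] \textit{A complex $V'\xrightarrow{u}V\xrightarrow{w}V''$ of strict maps is exact if it is exact modulo $\pi$.}
\end{itemize}

\pf (i) By (1.2.2), $T$ has shift $0$. Hence all $T^n$ preserve the closed submodules $V(d,\tau)$ for large $\tau$, and $T^n$ tends to $0$.

(ii) Choose controlled maps $h,h'$ with $\bar u\bar h\bar u=\bar u$ and $\bar w\bar h'\bar w=\bar w$. The map $1-\bar h'\bar w$ takes values in $\ker\bar w=\operatorname{im}\bar u$. Therefore
$$uh(1-h'w)+h'w=1-T\quad\text{with }\bar T=0.$$
On $\ker w$ we have $1-T=uh$. So $T$ and $\sum T^n$ preserve $\ker w$, and each $y\in\ker w$ equals $uh\sum T^ny$. $\square$

\no{1.4.} A \emph{based algebra} is a based module $D$ with a commutative $\V$-algebra structure such that, for large $\tau$,
$$1\in D(0,\tau),\qquad D(d,\tau)\,D(d',\tau)\subset D(d+d',\tau).$$
Give positive integer degrees to variables $x_1,\dots,x_n$. The monomials $x^\alpha$ then span a based algebra $P=\V[x]^\G$. As a ring it does not depend on the degrees. It is $\V[x]^\dag$ for $\G_{\rm lin}$ and $\V\langle x\rangle$ for $\G_{\rm all}$.

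\no{Lemma (1.5).} \textit{Let $g_1,\dots,g_n$ be elements of a based algebra $D$. There is a unique homomorphism $P\to D$ sending $x_i$ to $g_i$. It is controlled if $g_i=g_i'+\nu_i$, where $g_i'\in D(\deg x_i,\tau)$ and $\nu_i$ is nilpotent modulo $\pi$.}

\pf Suppose that the $g_i$ have this form. By (1.2.2), a power of each $\nu_i$ lies in $D(0,\tau)$ for large $\tau$. So all monomials in the $\nu_i$ lie in a single $D(c,\tau)$, and $g^\alpha\in D(\deg x^\alpha+c,\tau)$. In general, take the degrees of the $x_i$ so large that this applies with $\nu_i=0$. Uniqueness holds because $D$ is $\pi$-adically separated. $\square$

\no{Proposition (1.6).} \textit{The ring $P$ is noetherian, and $\pi$ lies in its Jacobson radical.}

\textit{Let $M=P^r/N$ be without $\pi$-torsion. Choose monomials of $P^r$ whose classes form a basis of $\bar M$ adapted to the quotient filtration, and let $V\subset P^r$ be the based module they span. Then $V\to M$ is bijective. Moreover $1=uh+\rho$, where $u:P^s\to P^r$ is $P$-linear with image $N$, $h$ is controlled, and $\rho:P^r\to V$ is controlled with shift $0$.}

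\pf Choose finitely many elements of $N$ whose reductions have leading forms generating $\operatorname{gr}\bar N$. They define a strict map $u$ with $\operatorname{im}\bar u=\bar N$. The projection of $k[x]^r$ onto $\bar V$ along $\bar N$ does not raise degrees. Hence there are controlled maps $h_1$ and $\rho_1:P^r\to V$, the latter with shift $0$, such that $uh_1+\rho_1=1-T$ and $\bar T=0$. Composing with $(1-T)^{-1}$ gives $h$ and $\rho$.

An element of $N\cap V$ reduces to $0$, so it is divisible by $\pi$ in $N\cap V$. Thus $N\cap V=0$. It follows that $V\simeq M$ and $N=\operatorname{im}u$.

So the $\pi$-saturation $J'$ of any ideal $J$ is finitely generated. Then $\pi^aJ'\subset J$ for some $a$, and $J/\pi^aJ'$ is finitely generated because $P/\pi^a$ is noetherian. Finally $1-\pi g$ is invertible for all $g$, by (1.3)(i). $\square$

\medskip
We regard such an $M$ as a based module. For large $\tau$, $M(d,\tau)$ is the image of $P^r(d,\tau)$. In particular a $\V$-flat quotient ring of $P$ is a based algebra. By evaluating on monomials one sees that the following maps between such modules are controlled: linear maps, maps that are semilinear over a controlled homomorphism, and maps satisfying a Leibniz rule.

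\no{1.7.} A \emph{$\G$-algebra} is a $\V$-flat quotient $B$ of some $\V[x]^\G$. We put $B_K=B[1/p]$ and $B_0=(B/\pi)_{\rm red}$. If $R=B[y]/J$ is of finite type over $B$, let $R^\G$ be the quotient of $\V[x,y]^\G$ by the relations of $B$, by $J$, and by the $\pi$-torsion. By (1.5) it is the universal $\G$-algebra over $B$ receiving $R$. We need four facts.

\begin{itemize}
\item[(a)] \textit{$\hat B$ is faithfully flat over $B$. If $R$ is flat over $B$, so is $R^\G$, and $R^\G/\pi^n=R/\pi^n$.} This follows from (1.6) and the local flatness criterion.

\item[(b)] \textit{The pair $(B,\pi)$ is henselian.} Indeed, Newton's method lifts a simple root by a series of linear growth in finitely many elements of $B$, and (1.5) applies.

\item[(c)] \textit{A finite $B$-algebra $B'$ without $\pi$-torsion is a $\G$-algebra. Hence $(R\otimes_BB')^\G=R^\G\otimes_BB'$ for flat $R$.} It suffices to treat $P[y]/(h_j(y_j))_j$ with $h_j$ monic of degree $n_j$. Give the $y_j$ large degrees. By (1.6), $\V[x,y]^\G/(h_j)$ is then based on the $x^\alpha y^\beta$ with $\beta_j<n_j$, so it equals $P[y]/(h_j)$.

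\item[(d)] \textit{If $\mathfrak n\subset B_K$ is maximal, the image of $B$ in $B_K/\mathfrak n^m$ is finite over $\V$.} By (a) and the Nullstellensatz for $\hat B_K$, the ring $B_K/\mathfrak n^m$ is finite over $K$. The image of $B$ is $\pi$-adically separated by (1.6), hence finite over the complete ring $\V$.
\end{itemize}

\no{1.8.} A \emph{lattice} in a finite $B_K$-module is a finite $B$-submodule which generates it. The lattices between $\pi^aM$ and $M$ correspond to coherent subsheaves of $M/\pi^aM$. So lattices are unaffected by completion. Also, a lattice contained in $M$ over an open subset of $\Spec\bar B$ extends: take the sections of $M$ whose restrictions lie in it. By rescaling and extending, one open set at a time, we can therefore choose compatible lattices on a finite affine cover.

\section*{2. Liftable case}

\no{2.1.} For a based module $V$, let $V^\flat$ be the Banach space over $k((\varpi))$ with orthonormal basis $\varpi^{\deg\eps_i}\eps_i$. An element of norm $\le|\varpi|^{-c}$ is a series $\sum_j\varpi^jy_j$, with $y_j\in\bar V$ of degree $\le j+c$. A controlled map $T$ induces a bounded map $T^\flat$, which applies $\bar T$ to each coefficient.

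The ring $P^\flat$ is the affinoid algebra of the polydisc $|x_i|\le|\varpi|^{-\deg x_i}$. For $M$ as in (1.6), the identity $1=uh+\rho$ gives
\begin{equation}
M^\flat=\bar M\otimes_{k[x]}P^\flat.\tag{2.1.1}
\end{equation}
In the rest of this section $B$ is a $\G$-algebra with generators $x$ of degree $1$.

\no{Theorem (2.2).} \textit{Let $C$ be a bounded complex of $B$-modules whose terms are based and whose differentials are controlled. Assume that $B(d,\tau)\,C^n(d',\tau)\subset C^n(d+d',\tau)$ for large $\tau$. Assume also that $H^*(\bar C)$ is finite over $\bar B$ and that $H^*(C^\flat)$ is finite over $B^\flat$.}

\textit{Then $H^*(C)$ is finite over $B$, and $H^n(\bar C)=0$ implies $H^n(C)=0$.}

\pf We first show that each differential $u:C^{n-1}\to C^n$ is strict. Let $Z\subset C^{n\flat}$ be the Banach module of cocycles. Generators of $H^n(C^\flat)$ give a surjection $C^{n-1,\flat}\oplus(B^\flat)^s\to Z$, which is open by Banach's theorem. The preimage of $\operatorname{im}u^\flat$ is the sum of $C^{n-1,\flat}$ and a submodule of $(B^\flat)^s$. Such submodules are closed [B-G-R, 3.7.3], so $\operatorname{im}u^\flat$ is closed.

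By Banach's theorem again, there is a $c$ such that every element of norm $\le1$ in $\operatorname{im}u^\flat$ has a preimage of norm $\le|\varpi|^{-c}$. Apply this to $\varpi^dy$, where $y\in\operatorname{im}\bar u$ has degree $d$, and take the coefficient of $\varpi^d$. We get a preimage of $y$ of degree $\le d+c$. Thus $u$ is strict, and the last assertion follows from (1.3)(ii).

Suppose now that $H^j(\bar C)=0$ for $j>n$. Then $H^{n+1}(C)=0$, so $H^n(C)\to H^n(\bar C)$ is onto. Lifting generators gives a map $B^s[-n]\to C$. Its cone $C_1$ satisfies the hypotheses of the theorem, and $H^j(\bar C_1)=0$ for $j\ge n$. Since $B$ is noetherian, $H^j(C)$ is finite if and only if $H^j(C_1)$ is. For any given $j$, finitely many repetitions produce a complex with $H^j=0$. $\square$

\no{2.3.} Let $Y$ be proper over $\bar B$, with a finite affine cover $(U_i)$, and put $U_I=\bigcap_{i\in I}U_i$. Let $A_I$ be $\G$-algebras over $B$ with $\bar A_I=\cO(U_I)$. Let $\mathcal F$ be a coherent sheaf on $Y$, and let $M_I$ be finite $A_I$-modules without $\pi$-torsion such that $\bar M_I=\mathcal F(U_I)$. No maps between the $A_I$ are assumed.

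Choose a finite tuple $y_i$ generating $\cO(U_i)$ over $\bar B$, and an integer $\lambda>0$. We present $A_I$ by the following generators:
\begin{itemize}
\item the generators $x$ of $B$, of degree $1$;
\item lifts of the $y_i$ for $i\in I$, of degree $\lambda$;
\item finitely many elements of $\pi A_I$, of degree $1$.
\end{itemize}
This is possible because the first two families generate $\bar A_I$, the scheme $Y$ being separated.

\no{Lemma (2.4).} \textit{For large $\lambda$, the alternating \v Cech complex of the $M_I^\flat$ has finite cohomology over $B^\flat$.}

\pf Let $Y^\flat$ be the analytification of $Y\otimes_{\bar B}B^\flat$. It is proper over the affinoid algebra $B^\flat$. Let $W_i$ be the affinoid domain $|y_i|\le|\varpi|^{-\lambda}$ in the analytification of $U_i$. As $\lambda$ grows these domains exhaust that open set. Since $Y^\flat$ is quasi-compact, the $W_i$ cover it for large $\lambda$.

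By (2.1.1), $M_I^\flat$ is the module of sections of $\mathcal F$ on $\bigcap_{i\in I}W_i$; the generators in $\pi A_I$ play no role. By Tate's acyclicity theorem, the \v Cech complex computes $H^*(Y^\flat,\mathcal F)$. This is finite over $B^\flat$ by Kiehl's theorem on coherent cohomology of proper rigid spaces [Ki]. $\square$

\medskip
Suppose that the $A_I$ and $M_I$ do have compatible restriction maps lifting those of $Y$ and $\mathcal F$. These maps are controlled by (1.5), so (2.2) applies to the \v Cech complex of the $M_I$. We need this when $Y=\Spec\bar B$.

\no{Corollary (2.5).} \textit{Let $g_1,\dots,g_n$ generate the unit ideal of $B$, and put $B_I=B[1/g_i:i\in I]^\G$. Finite projective $B_K$-modules are equivalent to compatible systems of finite projective $B_{I,K}$-modules. Each such module is resolved by its \v Cech complex.}

\pf Choose compatible lattices $M_I$ in a given system (1.8). The reduction of their \v Cech complex $C$ resolves a finite $\bar B$-module. By (2.2), $C$ resolves a finite $B$-module $M$, and $\bar M=H^0(\bar C)$. The maps $M\otimes B_I\to M_I$ are bijective modulo $\pi$, and their targets have no $\pi$-torsion. So they are bijective by Nakayama's lemma. If the $M_I$ come from a $B$-lattice $M'$, then $M'\to M$ is bijective for the same reason. Projectivity of $M_K$ follows from faithful flatness of $B\to\prod B_i$. $\square$

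\section*{3. Isocrystals}

\no{3.1.} An \emph{enlargement} of a variety $X$ is a $\G$-algebra $B$ together with a $k$-morphism $\Spec B_0\to X$. A \emph{$\G$-isocrystal} $E$ assigns to each enlargement a finite projective $B_K$-module $E_B$, with transitive isomorphisms $E_B\otimes_BB'\simeq E_{B'}$ for morphisms of enlargements. These objects form a category $\Isoc^\G(X/K)$. It is contravariant in $X$, and Zariski local by (2.5).

Let $\G\le\G'$, and let $\V\to\V'$ be an extension of complete discrete valuation rings which sends $\pi$ to a uniformizer. A $\G'$-algebra $B'$ over $\V'$ is the filtered union of its $\G$-subalgebras $B$ over $\V$. A morphism $\Spec B'_0\to X$ factors through some $\Spec B_0$, uniquely up to enlarging $B$. So the formula $E_{B'}=E_B\otimes_BB'$ defines \emph{extension of type and scalars}. We write $\hat E$ for the extension of $E$ to $\G_{\rm all}$.

\no{3.2.} Let $B$ be a $\G$-algebra, $Y$ an affine $B_0$-scheme of finite type, and $E$ a $\G$-isocrystal on $Y$. Choose a closed immersion, with ideal $\mathcal I$, of $Y$ into an affine $B$-scheme $\cP$ which is \'etale over some $\mathbb A^n_B$. The \emph{tube} is the projective system of enlargements
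$$T_m=\cO(\cP)[\mathcal I^m/\pi]^\G .$$
It pro-represents the functor sending a $\G$-algebra $B'$ over $B$ to the set of points of $\cP(B')$ which reduce into $Y(B'_0)$.

For a derivation $\partial$ of $\cO(\cP)$ over $B$, the derivation $\pi\partial$ extends to $T_m$. The transition isomorphisms over dual numbers then give $E_{T_m}$ an integrable connection. Put
$$R\Gamma(Y/B,E)=R\varprojlim_m\bigl(E_{T_m}\otimes\Omega^\bullet_{\cP/B}\bigr).$$
If $Y$ is only separated, choose a finite affine cover $(U_i)$ and immersions $U_i\subset\cP_i$. Then take the total \v Cech complex for the immersions $U_I\subset\cP_I=\prod_{i\in I}\cP_i$.

\no{Lemma (3.3).} \textit{As an object of the derived category, $R\Gamma(Y/B,E)$ is independent of the choices and functorial. Suppose that $Y$ lifts to an affine scheme $\cU$ \'etale over $\mathbb A^d_B$, and let $A=\cO(\cU)^\G$. Then $R\Gamma(Y/B,E)=E_A\otimes\Omega^\bullet_{\cU/B}$.}

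\pf Two immersions are compared through their product. By (1.7)(b), an \'etale map between ambient schemes induces an isomorphism of tubes. So it suffices to compare $\cP$ with $\cP\times\mathbb A^1$. After a translation, $Y$ lies in $\cP\times0$. The second tube is then the system $T_m[\xi,\xi^m/\pi]^\G$, and $E$ with its connection is pulled back from $T_m$.

The $m$-th term has a basis $\eps_i\xi^j\pi^{-\lfloor j/m\rfloor}$. Integration in $\xi$, from level $2m$ to level $m$, multiplies basis vectors by
$$\pi^{\lfloor(j+1)/m\rfloor-\lfloor j/2m\rfloor}/(j+1).$$
These factors are bounded, so integration is defined after inverting $p$. The two projective systems of complexes therefore have the same $R\varprojlim$.

Let $g_i\in\cO(\cP)$ define a principal open cover of an affine $Y$. The tubes of the intersections are the $T_m[1/g_i:i\in I]^\G$, so (2.5) gives descent for this cover. Independence of the cover follows by refinement, and functoriality by using product immersions. For the last assertion take $\cP=\cU$; then $T_m=A$ for large $m$. $\square$

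\no{3.4.} For $\G_{\rm all}$, the $T_{m,K}$ are the affinoid algebras of closed tubes exhausting $]Y[$. We recover convergent isocrystals and relative convergent cohomology [O].

For $\G_{\rm lin}$, embed an affine variety in $\mathbb A^n$ and close it up in $\mathbb P^n$. Consider the germs of strict neighbourhoods inside the closed tubes of radii $\eta<1$ of this closure. These germs and the dagger affinoids of the $T_{m,K}$ are cofinal in one another. The same holds for diagonal immersions and over a dagger base. We thus recover overconvergent isocrystals, and relative rigid cohomology over dagger affinoids [B 1], [B 2].

\section*{4. Frobenius}

\no{Proposition (4.1).} \textit{Let $B$ be a $\G$-algebra, and let $Y$ be smooth, separated and of finite type over $B_0$. Let $Q$ be a power of $p$ and $\mathrm{Fr}:Y\to Y^{(Q)}$ the relative Frobenius over $B_0$.}
\begin{itemize}
\item[(i)] \textit{Every $\G$-isocrystal $E$ on $Y$ is of the form $\mathrm{Fr}^*E'$.}
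\item[(ii)] \textit{For every $E'$, the map $R\Gamma(Y^{(Q)}/B,E')\to R\Gamma(Y/B,\mathrm{Fr}^*E')$ is an isomorphism.}
\end{itemize}

\pf (i) Let $A$ be an enlargement of $Y^{(Q)}$. The pullback of $\mathrm{Fr}$ is given by a finite flat extension $A_0\subset R$ with $R^Q\subset A_0$. Choose generators $r_j$ of $R$ and lifts $a_j\in A$ of the $r_j^Q$. Then
$$A'=A[y]/(y_j^Q-a_j)_j$$
is a $\G$-algebra, finite and free over $A$, with $A'_0=R_{\rm red}$. So it is an enlargement of $Y$.

The morphism $\mathrm{Fr}$ is injective on points with values in reduced rings. Hence each tensor power of $A'$ over $A$ carries a single induced structure of enlargement of $Y$. This gives a descent datum on $E_{A'}$, which defines $E'_A$. The same uniqueness shows that $E'_A$ is independent of $A'$, that it commutes with base change, and that $\mathrm{Fr}^*E'=E$.

(ii) The question is local on $Y$. By the finite free base change $B\to B\otimes_{\mathbb Z_p}\mathbb Z_p[\mu_Q]$, we may assume that $B$ contains $\mu_Q$. We may also assume that $Y$ is affine and \'etale over $\mathbb G_m^d$.

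Lift $Y^{(Q)}$ to an affine scheme \'etale over $\mathbb G^d_{m,B}$. Its pullback by the $Q$-th power map lifts $Y$. Let $A'\to A$ be the resulting map of $\G$-algebras. Then $A_K$ is Galois over $A'_K$ with group $\mu_Q^d$. So the de Rham complex over $A'_K$ is the invariant part of the one over $A_K$. The group acts as the identity on $Y$, hence on cohomology by (3.3). $\square$

\no{4.2.} Let $q=p^a$. Whenever Frobenius structures are considered, we fix a lift $\sigma:\V\to\V$ of the $q$-th power map of $k$. Let $F_X^*$ be extension of scalars by $\sigma$, followed by pullback along $X\to X^{(q)}$. The category $F\text{-}\Isoc^\G(X/K)$ consists of the $\G$-isocrystals $E$ equipped with an isomorphism $F_X^*E\simeq E$.

\section*{5. Proper and smooth case}

\no{Theorem (5.1).} \textit{Let $\G$ be a growth type, $f:X\to S$ a proper smooth morphism of varieties, $E\in\Isoc^\G(X/K)$ and $i\ge0$.}
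\begin{itemize}
\item[(1)] \textit{For each enlargement $B$ of $S$, the $B_K$-module $H^i(X_{B_0}/B,E)$ is finite and projective. These modules form an object $R^if_*E$ of $\Isoc^\G(S/K)$.}
\item[(2)] \textit{The formation of $R^if_*E$ commutes with every base change $S'\to S$, and with extension of type and scalars. In particular $\widehat{R^if_*E}=R^if_{{\rm conv}*}\hat E$.}
\item[(3)] \textit{$R^if_*$ induces a functor $F\text{-}\Isoc^\G(X/K)\to F\text{-}\Isoc^\G(S/K)$, and the isomorphisms in (2) respect Frobenius.}
\end{itemize}

\pf Fix an enlargement $B$ of $S$ and put $L(B)=R\Gamma(X_{B_0}/B,E)$. In the first five steps we show that $H^*L(B)$ is finite over $B_K$.

\step{(5.1.1) Reduction to a morphism defined modulo $p$.}
The kernel of $B/p\to B_0$ is nilpotent. So for a large power $Q$ of $p$, raising to the power $Q$ defines a homomorphism $B_0\to B/p$. Let $Y$ be the base change of $X_{B_0}$ along it. Then $Y$ is proper and smooth over $B/p$, and $Y_{B_0}=X_{B_0}^{(Q)}$. By (4.1), $L(B)$ is the cohomology of a $\G$-isocrystal on $Y_{B_0}$, which we again call $E$.

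Cover $Y$ by affine opens $U_1,\dots,U_n$ having \'etale coordinates. Lift each $U_j$ to an affine $B$-scheme $\cU_j$ with a tuple $t_j$ of \'etale coordinates. If $I$ has least element $\iota$, lift $U_I\to U_\iota$ to an affine \'etale morphism $\cU_I\to\cU_\iota$, and put $A_I=\cO(\cU_I)^\G$.

\step{(5.1.2) Lattices.}
For $y\in E_{A_j}$, the transition isomorphism on the tube of the diagonal shows that $\sum_\beta\nabla^\beta(y)\xi^\beta/\beta!$ converges over $A_j[\xi,\xi^m/\pi]^\G_K$ for every $m$. Taking $m\ge p$ gives $\nabla^\beta(y)\to0$. Hence the elements $\nabla^\beta(y)$, with $y$ in a finite generating set, span a lattice. This lattice is stable under $\nabla$, and its connection is topologically quasi-nilpotent.

By [B-O, 6.6], its completion is a crystal on $U_j/\hat B$. The transition maps of this crystal are the Taylor series, so they agree with those of $E$ after inverting $p$. The rescaling and extension procedure of (1.8) preserves stability under $\nabla$. We therefore obtain a single coherent crystal $\mathcal M$ on $Y/\hat B$ which is a lattice in $\hat E$. Let $M_I\subset E_{A_I}$ be the lattice with completion $\mathcal M(\hat A_I)$.

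The $\bar M_I$ are the sections of a coherent sheaf $\mathcal F$ with connection on $\bar Y=Y\otimes\bar B$. Present the $A_I$ as in (2.3), with $\lambda$ large enough for (2.4).

\step{(5.1.3) Divided powers.}
For $j\in I\setminus\{\iota\}$, lift $t_j|_{U_I}$ to a tuple $\tilde t_j$ in $\cO(\cU_I)$. Let $\xi$ be the collection of the differences $t_j-\tilde t_j$. \'Etale maps change neither tubes nor completed divided power envelopes. So the tube $(T_{I,m})_m$ of $U_I$ in $\cP_I=\prod_{j\in I}\cU_j$ is isomorphic to the system $A_I[\xi,\xi^m/\pi]^\G$. Likewise the completed divided power envelope of $U_I$ in $\cP_I$ is the completed divided power polynomial algebra $\hat D_I$ in $\xi$ over $A_I$.

Let $(\eps_l)$ be the basis of $A_I$. Let $D_I\subset\hat D_I$ be the based module with basis $\eps_l\xi^{[\beta]}$ and degrees
$$\deg(\eps_l\xi^{[\beta]})=\deg\eps_l+\lambda_I|\beta|.$$
The positive integers $\lambda_I$ will be chosen below; the set $D_I$ does not depend on them. Since $\xi^{[\beta]}\xi^{[\beta']}\in\mathbb Z\,\xi^{[\beta+\beta']}$, this is a based algebra. The $p$-th powers of the $\xi$ are divisible by $p$. So by (1.5) the canonical map $T_{I,m}\to\hat D_I$ lands in $D_I$ for large $m$.

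Put $N_I=M_I\otimes_{A_I}D_I$. It is a based module on the products of the basis vectors of $M_I$ with the $\xi^{[\beta]}$. Indeed, the controlled maps of (1.6), which split the presentations of $A_I$ and $M_I$, extend coefficientwise in $\xi$.

\step{(5.1.4) The face maps.}
For $J\subsetneq I$ there is a canonical divided power homomorphism $\theta:\hat D_J\to\hat D_I$. We claim that the $\lambda_I$ can be chosen so that every $\theta$ restricts to a controlled map $D_J\to D_I$. We choose them by descending induction on the cardinality of the index set, so $\lambda_I$ is already fixed when we choose $\lambda_J$.

The map $\theta$ is compatible with the maps of tubes. Hence it sends the generators of $A_J$, and the variables $\xi$ of $D_J$, into $D_I$.

Consider a generator of $A_J$. Its image is congruent, modulo $\ker(D_I\to\bar A_I)$, either to $0$ or to a generator of $A_I$ of the same degree. Every element of this kernel is nilpotent modulo $\pi$. By (1.5), $\theta$ is controlled on $A_J$, with some shift $c$.

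Now let $\eta$ be the image of one of the variables $\xi$. It vanishes on $U_I$, so $\eta=pb+\eta'$, where $b\in A_I$ and $\eta'$ has no constant term. Choose $\lambda_J$ and $\tau$ so large that $b$ and $\eta'$ lie in $D_I(\lambda_J,\tau)$, for all of the finitely many $I$ and $\eta$. We assert that
\begin{equation}
\eta^{[m]}\in D_I(m\lambda_J,\tau)\quad\text{for all }m.\tag{$*$}
\end{equation}
This bound holds for $(pb)^{[m]}=(p^m/m!)\,b^m$. The element $\eta'$ is a convergent sum of terms $s\,\eps_l\xi^{[\beta]}$, with $s\in\V$ and $\beta\ne0$, whose degrees $d$ satisfy $d\le\lambda_J+\tau(v(s))$. The $m$-th divided power of such a term is an integer multiple of $s^m\eps_l^m\xi^{[m\beta]}$. It lies in $s^mD_I(md,\tau)$, which is contained in $D_I(m\lambda_J,\tau)$ by (1.2.1). The addition formula for divided powers now gives $(*)$, since $D_I(m\lambda_J,\tau)$ is closed.

Multiplying these bounds, we see that $\theta$ sends each basis vector of degree $d$ into $D_I(d+c,\tau)$. This proves the claim.

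We have $N_I[1/p]=E_{T_{I,m}}\otimes_{T_{I,m}}D_I$. So $E$ provides compatible $\theta$-semilinear maps $N_J[1/p]\to N_I[1/p]$. They preserve the completed lattices, because $\mathcal M$ is a crystal. As $N_I$ is $\pi$-saturated in its completion, they send $N_J$ into $N_I$. Being semilinear over $\theta$, they are controlled.

\step{(5.1.5) Finiteness.}
Let $C$ be the total \v Cech complex of the de Rham complexes $N_I\otimes\Omega^\bullet_{\cP_I/B}$. It is a bounded complex of based $B$-modules with controlled differentials. It satisfies the multiplicative condition of (2.2), since the generators of $B$ keep their degrees in each $A_I$.

Setting $d\xi$ and the $\xi^{[\beta]}$ with $\beta\ne0$ equal to zero gives a map
$$N_I\otimes\Omega^\bullet_{\cP_I/B}\longrightarrow M_I\otimes\Omega^\bullet_{\cU_I/B}.$$
It is a homotopy equivalence with controlled inverse and homotopies. The latter are given, one variable at a time, by $\xi^{[m]}d\xi\mapsto\xi^{[m+1]}$. This has two consequences.

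First, the maps $T_{I,m}\to D_I$ induce a morphism $L(B)\to C[1/p]$. It is a quasi-isomorphism, because on each $U_I$ both sides are identified with $E_{A_I}\otimes\Omega^\bullet_{\cU_I/B}$, by (3.3).

Second, modulo $\pi$ the displayed maps are restriction to $\bar Y$, so they commute with the face maps. We obtain a map from $\bar C$ to the \v Cech complex of $\mathcal F\otimes\Omega^\bullet_{\bar Y/\bar B}$. It is a quasi-isomorphism, and so is the corresponding map of Banach complexes with source $C^\flat$. Hence $H^*(\bar C)$ is finite over $\bar B$, by properness. Also $H^*(C^\flat)$ is finite over $B^\flat$, by (2.4) applied to the sheaves $\mathcal F\otimes\Omega^j$.

Theorem (2.2) now shows that $H^*(C)$ is finite over $B$. Thus $H^*L(B)$ is finite over $B_K$.

\step{(5.1.6) Change of enlargement.}
Let $B\to B'$ be a morphism of enlargements of $S$. We show that $L(B)\otimes_B^LB'\to L(B')$ is an isomorphism.

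If $B'$ is finite over $B$, this can be checked on small affine opens of $X_{B_0}$. There $L(B)$ is given by a de Rham complex as in (3.3). Its terms are flat over $B$ and commute with finite base change, by (1.7)(a) and (c).

In general the cone is bounded above and has finite cohomology modules over $B'_K$. Let $\kappa$ be the residue field of a maximal ideal of $B'_K$. The image of $B'$ in $\kappa$ is finite over $\V$ by (1.7)(d), hence finite over both $B$ and $B'$. So the derived tensor product of the cone with $\kappa$ vanishes. By Nakayama's lemma the cone is zero.

\step{(5.1.7) Projectivity.}
Let $\mathfrak n\subset B_K$ be maximal with residue field $\kappa$, and put $R=B_K/\mathfrak n^m$. Since $K$ has characteristic zero, $\kappa$ lifts to a subfield of $R$. Let $B'\subset R$ be generated by $\cO_\kappa$ and the image of $B$. It is finite over $\V$, and $B'_0=(\cO_\kappa)_0$. So $B\to B'\leftarrow\cO_\kappa$ are morphisms of enlargements of $S$, and (5.1.6) gives
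$$L(B)\otimes^L_{B_K}R\simeq L(\cO_\kappa)\otimes_\kappa R.$$
The right side is a direct sum of shifts of free modules. By uniqueness of minimal free resolutions, the differentials of the minimal free resolution of $L(B)_{\mathfrak n}$ vanish modulo $\mathfrak n^m$. As $m$ is arbitrary, they vanish. Hence the modules $H^iL(B)$ are projective, and by (5.1.6) they commute with base change. This proves (1).

\step{(5.1.8) Proof of (2).}
Compatibility with $S'\to S$ is immediate, since an enlargement of $S'$ is an enlargement of $S$.

Let $\G'$ and $\V'$ be as in (3.1), and let $k'$ be the residue field of $\V'$. By (1) and (3.1), it suffices to compare $B$ with the $\G'$-algebra $B'$ over $\V'$ having the same generators and relations. Construct $C'$ over $B'$ from the base changes of the data defining $C$. Then $\bar B'=\bar B\otimes_kk'$ and $\bar C'=\bar C\otimes_kk'$. So $C\otimes^L_BB'\to C'$ is a quasi-isomorphism after derived reduction modulo $\pi$. Both sides are bounded above with finite cohomology modules, and $\pi$ lies in the Jacobson radical of $B'$. The map is therefore a quasi-isomorphism.

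\step{(5.1.9) Proof of (3).}
Let $f':X'\to S$ be the base change of $f$ by the absolute Frobenius $F_S$, and let $E'$ be the $\sigma$-linear pullback of $E$ to $X'$. By (2) and (4.1)(ii), we have canonical isomorphisms
$$F_S^*R^if_*E\xrightarrow{\ \sim\ }R^if'_*E'\xrightarrow{\ \sim\ }R^if_*F_X^*E.$$
We compose them with the isomorphism induced by the Frobenius of $E$. All these maps come from functoriality of cohomology, so they commute with the maps in (2). $\square$

\no{Remarks (5.2).}
\begin{itemize}
\item[(i)] For $\G_{\rm lin}$ the theorem gives back Berthelot's conjecture, in the form explained in (3.4); that case is due to Qin [Q]. For $\G_{\rm all}$ it is the direct image theorem for convergent isocrystals, which goes back to [O]. Our contribution is the range between these two types. The proof does not use either extreme case.
\item[(ii)] The proof is integral. The completion of $C$ is the usual complex computing $R\Gamma_{\rm cris}(Y/\hat B,\mathcal M)$. So this crystalline cohomology, including its torsion, descends to $B$.
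\item[(iii)] We treat growth as a structure on a convergent isocrystal, and the theorem transports this structure canonically. We do not claim that $E\mapsto\hat E$ is fully faithful.
\end{itemize}

\section*{6. Log-decay case}

Growth conditions are usually stated for the matrices of the connection and of Frobenius, as in [KM]. We check that this agrees with our definition.

Let $X$ be affine and \'etale over $\mathbb A^d_k$, with coordinates $t$. Let $A$ be the $\G$-algebra of an affine \'etale lift. By (1.7)(b) it has a $\sigma$-linear Frobenius lift $\varphi$ with $\varphi(t)=t^q$. A \emph{$(\varphi,\nabla)$-module} is a finite projective $A_K$-module $M$ with an integrable connection and a horizontal isomorphism $\Phi:\varphi^*M\simeq M$.

\no{Proposition (6.1).} \textit{Evaluation on $A$ is an equivalence from $F\text{-}\Isoc^\G(X/K)$ to the category of $(\varphi,\nabla)$-modules.}

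\pf Let $M$ be a $(\varphi,\nabla)$-module. By (1.7)(b), every enlargement $B$ receives a morphism from $A$. We must identify the pullbacks of $M$ along two such morphisms $u,u'$.

Choose a lattice $M^0$ and an integer $c$ such that the operators $\pi^c\nabla_j$ send $M^0$ into $\pi M^0$. They are controlled, with shift $0$ by (1.2.2). So for $y\in M^0$, all the elements $(\pi^c\nabla)^\beta y$ lie in one $M^0(d,\tau)$.

Suppose first that $u'(t)-u(t)=p\pi^{c+1}\eta$ with $\eta$ in $B$. The Taylor series is then
$$\sum_\beta u^*\bigl((\pi^c\nabla)^\beta y\bigr)\,(\pi\eta)^\beta\,\frac{p^{|\beta|}}{\beta!}.$$
Its terms tend to zero. Their coefficients, in terms of generators of $M^0$, can be taken in a single $B(d',\tau')$. So the series converges in $u^*M$ and defines the usual Taylor isomorphism.

In general the congruence holds for $u\varphi^n$ and $u'\varphi^n$ when $n$ is large. We transport their Taylor isomorphism by $\Phi^n$; this is Dwork's argument. Horizontality of $\Phi$ makes the result independent of $n$ and compatible with Frobenius, and integrability gives the cocycle condition. Conversely, the transition maps of an object of $F\text{-}\Isoc^\G(X/K)$ are given by the Taylor series under the above congruence, and they commute with Frobenius. So the two constructions are inverse to each other. $\square$

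\medskip
The ring $\V[x]^{\G_r}[1/p]$ consists of the series $\sum a_\alpha x^\alpha$ with
$$v(a_\alpha)/e\ \ge\ \tfrac1r\log_p(1+|\alpha|)-O(1).$$
By (6.1) and (2.5), an object of $F\text{-}\Isoc^{\G_r}(X/K)$ on a smooth variety is a compatible system of local $(\varphi,\nabla)$-modules over quotients of these rings. We call it an $F$-isocrystal with \emph{$r$-log-decay}. Theorem (5.1) now gives:

\no{Corollary (6.2).} \textit{Let $f:X\to S$ be a proper smooth morphism of smooth varieties, and let $r>0$. If $E$ is an $F$-isocrystal on $X$ with $r$-log-decay, then each $R^if_{{\rm conv}*}\hat E$ comes canonically from an $F$-isocrystal on $S$ with $r$-log-decay.} $\square$

\medskip
We end by showing that the intermediate types are distinct, and that the conclusion of the theorem is sharp. Let $g=\sum_{p\nmid n}a_nx^n\in\V\langle x\rangle$. Define a convergent unit-root $F$-isocrystal $L_g$ of rank one on $\mathbb A^1$ by
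$$\Phi(\eps)=\exp(p^2g)\,\eps,\qquad \nabla\eps=-p^2\sum_{j\ge0}(\varphi^j)^*(dg)\otimes\eps .$$

\no{Proposition (6.3).} \textit{If $L_g$ comes from $F\text{-}\Isoc^\G(\mathbb A^1/K)$, then $g\in\V[x]^\G$. The converse holds if $\tau(n+e)\ge p\,\tau(n)$ for all $\tau\in\G$ and all $n$, for example if $\G=\G_r$ with $r\ge1$.}

\pf Put $P=\V[x]^\G$. Suppose that $L_g$ is the completion of a $(\varphi,\nabla)$-module $M$ over $P_K$. By density, $M$ contains a vector $\exp(p^2b)\eps$ with $b\in\V\langle x\rangle$. This vector is a basis of $M$ by faithful flatness. Frobenius multiplies it by $\exp(p^2h)$, where $h=g+\varphi(b)-b$. So $\exp(p^2h)\in1+p^2P$. The series $p^{-2}\log(1+p^2y)$ has linear growth, so $h\in P$ by (1.5). Say $h\in P(d,\tau)$.

For $p\nmid n$ and $j\ge1$ the coefficients satisfy
$$h_n=a_n-b_n,\qquad h_{nq^j}=\sigma(b_{nq^{j-1}})-b_{nq^j}.$$
Let $a_n\ne0$. If $v(h_{nq^j})>v(a_n)$ for all $j\ge0$, then $v(b_{nq^j})=v(a_n)$ for all $j$, which is impossible in $\V\langle x\rangle$. So $v(h_{nq^j})\le v(a_n)$ for some $j$. This gives $n\le nq^j\le d+\tau(v(a_n))$, and hence $g\in P$.

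Conversely let $g\in P$, and put $g_1=p^2x\,dg/dx$. Then $g_1\in P(0,\tau)$ for large $\tau$. The hypothesis on $\tau$ implies that $q\varphi$ preserves $P(0,\tau)$. So the connection form $-\sum_j(q\varphi)^j(g_1)\,dx/x$ lies in $P\,dx$. Also $\exp(p^2g)\in P$, and (6.1) applies. $\square$

\medskip
Let $\G$ satisfy the hypothesis of (6.3), and let $\G'$ be any type with $\V[x]^\G\not\subset\V[x]^{\G'}$. Take $g=xg_0(x^p)$, with $g_0$ in the first ring but not in the second. For the projection $f:\mathbb P^n\times\mathbb A^1\to\mathbb A^1$, the coefficient $f^*L_g$ has growth $\G$. Its nonzero convergent direct images are Tate twists of $L_g$, and none of them has growth $\G'$. In particular, for $r\ge1$ the rate $r$ in (6.2) cannot be lowered.

\section*{References}

\begin{itemize}
\item[{[B 1]}] P. Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France 23 (1986), 7--32.
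\item[{[B 2]}] P. Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a supports propres}, pr\'epublication IRMAR 96-03 (1996).
\item[{[B-O]}] P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.
\item[{[B-G-R]}] S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\item[{[Ca]}] D. Caro, \emph{On the stability of the overconvergence under the direct image by a proper smooth morphism}, arXiv:0811.4740.
\item[{[D'A]}] M. D'Addezio, \emph{Edged crystalline cohomology}, notes, 2024.
\item[{[D-S]}] B. Dwork, S. Sperber, \emph{Logarithmic decay and overconvergence of the unit root and associated zeta functions}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).
\item[{[E-V]}] V. Ertl, A. Vezzani, \emph{Berthelot's conjecture via homotopy theory}, arXiv:2406.02182.
\item[{[Et]}] J.-Y. \'Etesse, \emph{Images directes III: $F$-isocristaux surconvergents}, arXiv preprint, 2009.
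\item[{[Fu]}] W. Fulton, \emph{A note on weakly complete algebras}, Bull. Amer. Math. Soc. 75 (1969).
\item[{[Ki]}] R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).
\item[{[KM]}] J. Kramer-Miller, \emph{Slope filtrations of $F$-isocrystals and logarithmic decay}, Math. Res. Lett. 28 (2021).
\item[{[La]}] C. Lazda, \emph{Incarnations of Berthelot's conjecture}, arXiv:1508.06787.
\item[{[Me]}] D. Meredith, \emph{Weak formal schemes}, Nagoya Math. J. 45 (1972).
\item[{[M-W]}] P. Monsky, G. Washnitzer, \emph{Formal cohomology I}, Ann. of Math. 88 (1968).
\item[{[O]}] A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. 51 (1984).
\item[{[Q]}] J. Qin, \emph{The arithmetic de Rham stack}, arXiv:2608.20203.
\item[{[Sh]}] A. Shiho, \emph{Relative log convergent cohomology and relative rigid cohomology II}, arXiv:0707.1743.
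\item[{[Tsu]}] N. Tsuzuki, \emph{On base change theorem and coherence in rigid cohomology}, Doc. Math., Extra Volume Kato (2003).
\item[{[W 1]}] D. Wan, \emph{Meromorphic continuation of $L$-functions of $p$-adic representations}, Ann. of Math. 143 (1996).
\item[{[W 2]}] D. Wan, \emph{Noetherian subrings of power series rings}, Proc. Amer. Math. Soc. 123 (1995).
\end{itemize}

\end{document}
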